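\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ii}{\mathrm i}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\ve}{\mathbf e}
\newcommand{\head}[1]{\vskip3mm\noindent{\bf #1}\ }
\newcommand{\qed}{\hfill$\square$}
\begin{document}

\begin{center}
{\large\bf Joint universality of Hurwitz and Lerch zeta functions\\
with irrational parameters}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract.} We determine which finite families of Hurwitz and Lerch
zeta functions with irrational parameters are jointly universal in
$\frac12<\Re s<1$. The parameters may be algebraic or transcendental and
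may satisfy arbitrary algebraic relations. The only obstruction is a linear
identity of the kind given by the multiplication formula. In its absence the
family is also jointly universal with Dirichlet $L$-functions.
\end{quote}

\section{Introduction.}

Write $s=\sigma+\ii t$ and $e(x)=e^{2\pi\ii x}$. For $\alpha>0$ and
$\lambda\in\R$, the Lerch zeta function is the continuation of
\[
L(\lambda,\alpha,s)=\sum_{n=0}^\infty e(\lambda n)(n+\alpha)^{-s},
\]
and $\zeta(s,\alpha)=L(0,\alpha,s)$ is the Hurwitz zeta function. Different
parameters are linked by multiplication formulas, the simplest being
\[
2^s\zeta(s,2\alpha)=\zeta(s,\alpha)+\zeta(s,\alpha+\tfrac12). \tag{1.1}
\]

By a {\sl target} we mean a pair $(E,f)$, where $E$ is a compact subset of
$\frac12<\sigma<1$ with connected complement, and $f$ is continuous on $E$
and holomorphic in its interior. Functions $L_1,\dots,L_r$ are
{\sl jointly universal} if, for all targets $(E_j,f_j)$ and all
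$\varepsilon>0$,
\[
\liminf_{T\to\infty}\frac1T\,{\rm meas}\Big\{\tau\in[0,T]:\
\max_{j}\max_{s\in E_j}|L_j(s+\ii\tau)-f_j(s)|<\varepsilon\Big\}>0.
\tag{1.2}
\]
The $f_j$ are allowed to have zeros, so this is what is often called strong
universality. The prototype is due to Voronin [20], Gonek [6] and Bagchi [2].

\head{Theorem A.} Let $\chi_1,\dots,\chi_r$ be pairwise inequivalent
Dirichlet characters. Then (1.2) holds for $L_j(s)=L(s,\chi_j)$, provided
that each $f_j$ has no zero on $E_j$.

\vskip3mm
Which families $L(\lambda_j,\alpha_j,s)$ are jointly universal? Nakamura [16]
treated algebraically independent $\alpha_j$ and gave examples of failure.
Laurin\v cikas [8] treated Hurwitz zeta functions for which all the numbers
$\log(n+\alpha_j)$ are linearly independent over $\Q$. Mishou [14] dealt with
two Hurwitz zeta functions with transcendental $\alpha_1$ and
$\alpha_2\in\Q(\alpha_1)$. Dubickas [5] extended this to certain families in
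which the last parameter is a rational function of the others, these being
algebraically independent. Lee, Nakamura and Pa\'nkowski [11] settled the case
of a single transcendental $\alpha$ and distinct $\lambda_j$. Mishou [13] also
proved the analogue of (1.2) for the pair $\zeta(s)$, $\zeta(s,\alpha)$ with
$\alpha$ transcendental. The extension of that theorem to algebraic
irrational $\alpha$ is recorded as an open problem in [9].

Much less is available for algebraic parameters. Gonek [6] conjectured that a
single such $\zeta(s,\alpha)$ is universal. A proof was announced in the
preprint [17], but the later papers of Sourmelidis and Steuding [18] and
Mine [12] regard the conjecture as open. They obtain approximation theorems
outside a set of exceptional $\alpha$ that depends on the target and on
$\varepsilon$.

We answer the question above for all irrational parameters.

\head{Theorem 1.} Let $\alpha_1,\dots,\alpha_r$ be positive irrational
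numbers, let $\lambda_1,\dots,\lambda_r$ be real, and put
$L_j(s)=L(\lambda_j,\alpha_j,s)$. The following are equivalent.

(i) $L_1,\dots,L_r$ are jointly universal.

(ii) The points $(L_1(\frac34+\ii\tau),\dots,L_r(\frac34+\ii\tau))$,
$\tau\ge0$, are dense in $\C^r$.

(iii) There is no identity
\[
\sum_{j=1}^r c_jq_j^{-s}L_j(s)=\sum_{\nu=1}^{n}d_\nu y_\nu^{-s} \tag{1.3}
\]
with positive integers $q_j$, complex $c_j$ not all zero, $n\ge0$,
$d_\nu\in\C$ and $y_\nu>0$.

\head{Theorem 2.} If (iii) holds, then (1.2) remains true when $L$-functions
of pairwise inequivalent Dirichlet characters are added to the family,
provided that the targets of the added functions have no zeros.

\vskip3mm
In particular Mishou's theorem for $\zeta(s)$, $\zeta(s,\alpha)$ holds for
every irrational $\alpha$. Condition (iii) is automatic for $r=1$, which
covers Gonek's conjecture. Our concern is the interaction between different
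parameters, which the case $r=1$ does not address. We shall see that (iii)
says that an explicit finite matrix has rank $r$. Here are two simple cases.

\head{Corollary 1.} Let all $\alpha_j>0$ be irrational.

(a) $\zeta(s,\alpha_1)$ and $\zeta(s,\alpha_2)$ are jointly universal if and
only if $\alpha_1-\alpha_2\notin\Z$.

(b) Suppose that the pairs $(\lambda_j,\alpha_j)$ are distinct modulo $\Z^2$,
and that $\alpha_j-q\alpha_k\notin\Q$ for all $j,k$ and all positive rational
$q\ne1$. Then $L_1,\dots,L_r$ are jointly universal.

\head{Corollary 2.} Assume (iii). Let $s_1,\dots,s_n$ be distinct points of
$\frac12<\sigma<1$ and let $k_0\ge0$. Then the vectors
\[
\big(L_j^{(k)}(s_\nu+\ii\tau)\big)_{j\le r,\ 0\le k\le k_0,\ \nu\le n},
\qquad\tau\ge0,
\]
are dense in $\C^{r(k_0+1)n}$, so these functions of $\tau$ satisfy no
nontrivial continuous relation. Moreover, if
$\frac12<\sigma_1<\sigma_2<1$, then every nontrivial linear combination of
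the $L_j$ has $\gg T$ zeros in $\sigma_1<\sigma<\sigma_2$, $0<t<T$, for large
$T$.

\vskip3mm
Irrationality cannot be dropped from Theorem 1. The function
$\zeta(s,1)=\zeta(s)$ satisfies (iii), but it has only $o(T)$ zeros in such a
rectangle.

Part of our argument resembles the proof by Chiang and Feng [4] of the difference
independence of $\zeta(s)$. They vary large primes independently. They then
rule out the resulting linear relations by the scarcity of zeros of an
exponential sum and by a Vandermonde determinant. Lemma 5 below also
involves Vandermonde determinants. We use Bagchi's idea [1] of passing
to a random series (see [12] for algebraic parameters), and Cassels' idea [3]
of using large prime ideal factors of $n+\alpha$.

Cassels' induction on $n$ is not available for several parameters, because a
large prime factor of $n+\alpha_1$ may divide $n'+\alpha_2$ with $n'$ smaller
than $n$. We therefore let each prime disturb terms of all sizes in all the
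series. The disturbance is bounded by counting multiplicative relations of
unbounded length (Lemma 4; for relations of fixed length see [7]). It is then
cancelled, in all the series at once, by Brouwer's fixed point theorem.

\section{Proof of a random version of Theorem 1.}

Throughout this section $\xi_1,\dots,\xi_R$ are positive irrational numbers
and $\lambda_1,\dots,\lambda_m$ are real numbers such that, for integers
$n,n'\ge0$,
\[
\frac{n+\xi_i}{n'+\xi_{i'}}\notin\Q\ \text{ if }(i,n)\ne(i',n'),\qquad
\lambda_l-\lambda_{l'}\notin\Q\ \text{ if }l\ne l'. \tag{2.1}
\]
Put $\cX_i=\{n+\xi_i:n\ge0\}$ and $\cX=\bigcup\cX_i$. For $x=n+\xi_i$ put
\[
\ve(x)=(e(\lambda_1n),\dots,e(\lambda_mn))\in\C^m.
\]
Let $\cG$ be the multiplicative group generated by $\cX$ and $\Q_{>0}$. Let
$\Omega$ be its compact group of characters, with Haar probability measure
$\mathbb P$.

Fix a rectangle $\cD=\{\sigma_1<\sigma<\sigma_2,\ |t|<t_0\}$ with
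$\frac12<\sigma_1<\sigma_2<1$, and let $\|\cdot\|$ be the $L^2(\cD)$ norm. For
$X\in\Omega$ define
\[
F_z(s,X)=\Big(\sum_{x\in\cX_i,\ x<z}X(x)\ve(x)x^{-s}\Big)_{1\le i\le R}
\in\C^{Rm}.
\]

\head{Theorem 3.} Let $\Phi(s,X)=\sum_yX(y)g_y(s)$ be a finite sum, where
$y\in\cG$ and the $g_y:\C\to\C^{Rm}$ are entire. Let $\varepsilon,\rho>0$.
There are $c>0$ and an unbounded set of $z$ such that
\[
\mathbb P\big(X\in\cA,\ \|F_z(\cdot,X)-\Phi(\cdot,X)\|<\varepsilon\big)\ge c
\]
for every Borel set $\cA\subset\Omega$ that depends only on $X|_{\Q_{>0}}$
and has $\mathbb P(\cA)\ge\rho$.

\vskip3mm
The proof rests on six lemmas. The first lets us treat transcendental and
algebraic parameters together.

\head{Lemma 1.} There is a $\Q$-algebra homomorphism
$\varphi:\Q[\xi_1,\dots,\xi_R]\to\overline\Q$ with
$\varphi(\xi_i)\notin\Q$ for every $i$.

\head{Proof.} Let $V\subset\C^R$ be the smallest variety defined over
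$\overline\Q$ that contains $(\xi_1,\dots,\xi_R)$. It is irreducible. The
$i$-th coordinate is constant on $V$ if $\xi_i$ is algebraic, and nonconstant
otherwise. Nonconstant coordinates are open maps on the smooth part of $V$.
Hence they are simultaneously nonreal on a nonempty open subset of $V$.
Algebraic points are dense in $V$, so this subset contains one. Evaluation at
that point defines $\varphi$. \qed

\vskip3mm
Let $K$ be a Galois number field containing all the $\varphi(\xi_i)$, let
$d=[K:\Q]$, and let $\Nm$ be the absolute norm. Since $\varphi(x)\ne0$ for
$x\in\cX$, the map $\varphi$ induces a homomorphism $\cG\to K^*$. Choose an
integer $b\ge1$ such that every $\beta_i=b\varphi(\xi_i)$ is an algebraic
integer, and choose automorphisms $\iota_i$ of $K$ with
$\iota_i\beta_i\ne\beta_i$. Put
\[
\tilde x=b\varphi(x)\quad(x\in\cX),\qquad
[\mathfrak q]=(\Nm\mathfrak q)^{1/d}
\quad(\mathfrak q\text{ an integral ideal}).
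\]
Then $[\tilde x]\asymp x$.

Fix $0<h\le\frac12$ with $h|s|\le1$ on $\cD$. We cut $\cX_i$ into
{\sl blocks}
\[
B_{ij}=\cX_i\cap[M_j,M_{j+1}),\qquad M_j=e^{jh}.
\]
For $x\in B_{ij}$ put $u_x=h^{-1}\log(x/M_j)\in[0,1)$. When a block is under
discussion we write $M=M_j$, and $J$ is the least integer with $(J+1)!\ge M$.
Thus $|B_{ij}|\asymp M$, and $C^J=M^{o(1)}$ for every constant $C>0$. We use
only blocks with $j\ge j_0$, where $j_0$ is large. Implied constants do not
depend on $j$ or $j_0$.

\head{Lemma 2.} If $\mathfrak q$ divides $\tilde x$ and $\tilde x'$, where
$x\neq x'$ lie in the same $\cX_i$, then $[\mathfrak q]^2\ll|x-x'|$. In
particular $\mathfrak q$ divides $\tilde x$ for at most
$O(1+M[\mathfrak q]^{-2})$ elements $x$ of $B_{ij}$.

\head{Proof.} Both $\mathfrak q$ and $\iota_i\mathfrak q$ divide the integer
$b(x-x')$. Their greatest common divisor divides
$\tilde x-\iota_i\tilde x=\beta_i-\iota_i\beta_i$. So
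$\mathfrak q\cdot\iota_i\mathfrak q$ divides
$b(x-x')(\beta_i-\iota_i\beta_i)\ne0$. Take norms. \qed

\vskip3mm
Call $x\in\cX$ a {\sl candidate} if $x\ge M_{j_0}$ and $\Nm\tilde x$ has a
prime factor exceeding $2x$. For each candidate fix such a prime $p_x$. The
next lemma is Chebyshev's classical argument, as used by Cassels.

\head{Lemma 3.} If $j_0$ is large, at least one third of the elements of each
$B_{ij}$ are candidates.

\head{Proof.} For $x=n+\xi_i$, the norm $\Nm\tilde x$ is a power of $|f(n)|$,
where $f\in\Z[n]$ is irreducible over $\Q$ of degree $d_i\ge2$. Let
$\omega(q)$ be the number of roots of $f$ modulo $q$. We use the standard
estimates $\omega(p^k)\ll1$ and
$\sum_{p\le y}\omega(p)p^{-1}\log p=\log y+O(1)$.

Put $\ell=|B_{ij}|$. The sum of $\log|f(n)|$ over the block is
$d_i\ell\log M+O(M)$. The primes $p\le2M_{j+1}$ contribute at most
\[
\sum_{p\le2M_{j+1}}\ \sum_{p^k\ll M^{d_i}}
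\omega(p^k)\Big(\frac{\ell}{p^k}+1\Big)\log p=\ell\log M+O(M).
\]
Each $n$ contributes at most $d_i\log M+O(1)$. So at least
$(1-1/d_i-o(1))\ell$ values $f(n)$ have a larger prime factor. \qed

\vskip3mm
The norm of $bn+\beta_i$ is a polynomial in $n$ with at most $d$ roots modulo
any large prime. Consequently
\[
\text{a given prime equals $p_x$ for at most $Rd$ candidates $x$.} \tag{2.2}
\]
For a candidate $x\in\cX_i$, choose a prime ideal $\mathfrak p\mid\tilde x$
above $p_x$. Then $\iota_i\mathfrak p\nmid\tilde x$, since otherwise
$\iota_i\mathfrak p$ would divide $\beta_i-\iota_i\beta_i$. Also
$1\le{\rm ord}_{\mathfrak p}\tilde x\le d$. Both statements hold for large
$j_0$. Define a homomorphism $v_x:\cG\to\frac1{d!}\Z$ by
\[
v_x(y)=\frac{{\rm ord}_{\mathfrak p}\varphi(y)
-{\rm ord}_{\iota_i\mathfrak p}\varphi(y)}{{\rm ord}_{\mathfrak p}\tilde x}.
\]
It satisfies
\[
v_x(x)=1,\qquad v_x(\Q_{>0})=0,\qquad
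|v_x(y)|\le{\rm ord}_{p_x}\Nm\tilde y\quad(y\in\cX). \tag{2.3}
\]

A {\sl relation} in $B_{ij}$ is a triple $(y,y',a)$ of the following kind. The
elements $y,y'\in B_{ij}$ are distinct, and $a=(a_x)$ is a finitely supported
integer vector indexed by the candidates. The support of $a$ does not contain
$y$, the primes $p_x$ with $a_x\neq0$ are distinct, and
\[
\frac y{y'}=\prod_xx^{a_x},\qquad
\prod_xp_x^{|a_x|}\ \Big|\ \Nm(\tilde y\tilde y'). \tag{2.4}
\]
The candidates involved may lie in any of the sets $\cX_{i'}$, and they may be
larger than $M$.

\head{Lemma 4.} Let $\epsilon>0$ and let $j_0$ be large in terms of
$\epsilon$. Then, for $0<\eta\le\frac12$,
\[
\sum_{(y,y',a)}\ \prod_{a_x\ne0}x^{-\eta}\ll_\epsilon
M^{2-2\eta-\eta/50+\epsilon},
\]
the sum being over all relations in $B_{ij}$.

\head{Proof.} Write $A\lesssim B$ if, for each $\epsilon>0$, we have
$A\ll_\epsilon M^\epsilon B$ once $j_0$ is large in terms of $\epsilon$. An
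ideal of norm $M^{O(1)}$ has $\lesssim1$ divisors. Let $a^+$ and $a^-$ be the
positive and negative parts of $a$. We begin with three observations.

(A) Given $y$ and $y'$, there are $\lesssim1$ vectors $a$. Indeed, by (2.2)
and (2.4) it suffices to choose a divisor of $\Nm(\tilde y\tilde y')$ and, for
each of its $o(\log M)$ distinct prime factors, a candidate and a sign.

(B) By (2.4) we have $\prod x^{|a_x|}\ll M^{2d}$. Hence
$\sum|a_x|\ll\log M/\log M_{j_0}$ and $b^{\sum|a_x|}\lesssim1$. The number of
nonnegative vectors $(a_x)$ with $\prod x^{a_x}\ll M^{2d}$ and
$\prod_{a_x>0}x\le U$ is
\[
\ll UM^{2d\epsilon}\prod_{x\in\cX,\,x\ge2}
\Big(1+x^{-1}\sum_{k\ge1}x^{-k\epsilon}\Big),
\]
and so is $\lesssim U$.

(C) Put $\Pi=\prod_{a_x>0}\tilde x^{a_x}$,
$\mathfrak g=(\tilde y,\tilde y')$ and $\mathfrak d=(\tilde y,\Pi)$. Applying
$\varphi$ to (2.4), we see that $\tilde y$ divides
$\tilde y'\,\Pi\,b^{\sum|a_x|}$. With Lemma 2 this gives
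\[
M\lesssim[\mathfrak g][\mathfrak d],\qquad[\mathfrak g]\ll M^{1/2}. \tag{2.5}
\]
Thus $M\lesssim[\mathfrak d]^2$. Given $a^+$, there are $\lesssim1$ choices
for the divisor $\mathfrak d$ of $\Pi$. By Lemma 2 there are then $\lesssim1$
choices for $y$. In the same way $a^-$ leaves $\lesssim1$ choices for $y'$.

Let $V(U,U')$ be the number of relations with
\[
U\le\prod_{a_x>0}x<2U,\qquad U'\le\prod_{a_x<0}x<2U',
\]
where $U$ and $U'$ are powers of $2$. Only $O(\log^2M)$ pairs $(U,U')$ occur.
It is therefore enough to show that
\[
V(U,U')(UU')^{-\eta}\lesssim M^{2-2\eta-\eta/50}. \tag{2.6}
\]
By (A), (B) and (C),
\[
V(U,U')\lesssim\min(U,M)\min(U',M).
\]
The quantity $\min(U,M)U^{-\eta}$ is always at most $M^{1-\eta}$. It is at
most $M^{1-\eta-\eta/50}$ unless $M^{49/50}\le U\le M^{51/50}$. So we may
assume that both $U$ and $U'$ lie in this range. Then
$(UU')^{-\eta}\le M^{-2\eta+1/50}$, and (2.6) will follow from
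\[
V(U,U')\lesssim M^{2-3/50}. \tag{2.7}
\]
We divide the relations into three classes.

{\sl Case 1: some $x\ge M^{1/10}$ has $a_x>0$.} Choose $a^-$ and $y'$, in
$\lesssim U'$ ways. Choose the entries of $a^+$ other than $a_x$, in
$\lesssim UM^{-1/10}$ ways. Choose the exponent $k=a_x\ll\log M$ and the index
$i'$ with $x\in\cX_{i'}$. Then $y=cx^k$ with a known real $c>0$.

This equation has at most $k$ solutions with $y\neq x$. Otherwise the
polynomial $c(n+\xi_{i'})^k-\xi_i$ would take integer values at $k+1$
integers, so its coefficients would be rational. Then $c\in\Q$. If $k\ge2$,
the coefficient $kc\,\xi_{i'}$ gives a contradiction. If $k=1$, then
$y/x\in\Q$, and (2.1) forces $y=x$. Hence this case contributes
$\lesssim UU'M^{-1/10}\le M^{2-3/50}$.

{\sl Case 2: $[\mathfrak g]\ge M^{1/4}$.} Choose $y$, then the divisor
$\mathfrak g$ of $\tilde y$, then $y'$. By Lemma 2 and (A), the contribution
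is $\lesssim M^{3/2}$.

{\sl Case 3: all remaining relations.} Now $M^{3/4}\lesssim[\mathfrak d]$ by
(2.5), and all elements of the support of $a^+$ are less than $M^{1/10}$.
Distribute these elements one at a time between two sets, always adding to the
set with the smaller product. Each set then has product at most
$(2U)^{1/2}M^{1/20}$. Write $\Pi=\Pi_1\Pi_2$ accordingly. Since $\mathfrak d$
divides $(\tilde y,\Pi_1)(\tilde y,\Pi_2)$, one of these two ideals, say
$\mathfrak d_1$, satisfies $M^{3/8}\lesssim[\mathfrak d_1]$. By (B) there are
$\lesssim U^{1/2}M^{1/20}$ choices for $\mathfrak d_1$. Lemma 2 leaves
$\lesssim M^{1/4}$ choices for $y$, and there are $O(M)$ choices for $y'$. By
(A), the contribution is $\lesssim M^{1.81}$.

This proves (2.7). \qed

\vskip3mm
For the next lemma we need Szemer\'edi's theorem [19] in the following form.
There is $W=W(m)$ such that any $W/32$ or more integers out of $W$ consecutive
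ones contain an arithmetic progression of $m$ terms.

\head{Lemma 5.} Let $j$ be large, and let $B\subset B_{ij}$ satisfy
$|B|\ge|B_{ij}|/4$. For $0\le k\le J$ and $0\le\mu<m$ there are sets
$P_{k\mu}\subset B$, called {\sl pools}, points $\hat u_k\in[0,1]$ and vectors
$\hat\ve_{k\mu}\in\C^m$ with the following properties.

(a) $|P_{k\mu}|\ge M^{1-o(1)}$, uniformly in $B$.

(b) $|u_x-\hat u_k|+|\ve(x)-\hat\ve_{k\mu}|\ll1000^{-J}$ for
$x\in P_{k\mu}$.

(c) The linear map
\[
\Lambda:\ (w_{k\mu})\longmapsto
\Big(\sum_{k,\mu}w_{k\mu}\hat\ve_{k\mu}\hat u_k^{\,\nu}\Big)_{0\le\nu\le J}
\]
of $\C^{m(J+1)}$ is invertible, and $\Lambda^{-1}$ has norm $O(350^J)$ with
respect to the maximum norm.

\head{Proof.} Put $\ell=|B_{ij}|$ and $I=32(J+1)$. Cut $[0,1)$ into $I$ equal
intervals. Each contains $u_x$ for at most $2\ell/I$ elements $x\in B_{ij}$.
So at least $I/16=2(J+1)$ of them contain $u_x$ for at least $\ell/(8I)$
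elements $x\in B$. Taking every second one of these, we get $J+1$ pairwise
nonadjacent intervals. Number them from left to right by $k$.

Cut the part of $B_{ij}$ belonging to the $k$-th interval into runs of $W$
consecutive elements. At least $\ell/(16IW)-1$ runs contain $W/32$ or more
elements of $B$. Each such run contains a progression
$x,x+g,\dots,x+(m-1)g$ in $B$ with $1\le g\le W$.

By the pigeonhole principle we can keep
\[
\gg(\ell/I)\,1000^{-(m+1)J}=M^{1-o(1)}
\]
of these progressions, all with the same difference $g=g_k$, such that $u_x$
and $\ve(x)$ vary by $O(1000^{-J})$ over their first terms $x$. Let $x_k$ be
one of these first terms. Let $P_{k\mu}$ consist of the terms $x+\mu g_k$, and
put $\hat u_k=u_{x_k}$ and $\hat\ve_{k\mu}=\ve(x_k+\mu g_k)$. Then (a) and (b)
hold.

Inverting $\Lambda$ amounts to solving two Vandermonde systems. The first has
nodes $\hat u_k$, with $|\hat u_k-\hat u_{k'}|\ge|k-k'|/I$. The absolute
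values of the coefficients of the $k$-th Lagrange polynomial sum to at most
\[
\frac{(2I)^J}{k!\,(J-k)!}\le\frac{(4I)^J}{J!}\le(128e)^J\le350^J.
\]
This system determines the vectors $\sum_\mu w_{k\mu}\hat\ve_{k\mu}$. For each
$k$, the second system has matrix $(e(\lambda_lg_k\mu))_{l,\mu}$, up to row
factors of modulus one. It is invertible by (2.1). Its inverse is bounded,
because $g_k\le W$. \qed

\head{Lemma 6.} Let $g$ be entire, $\sigma_3>\sigma_2$ and $\epsilon>0$. There
are numbers $b_j$, $j\ge j_0$, only finitely many of them nonzero, such that
\[
|b_j|\le\epsilon M_j^{\sigma_3},\qquad
\Big|g(s)-\sum_jb_jM_j^{-s}\Big|\le\epsilon\quad(s\in\cD).
\]

\head{Proof.} The substitution $w=e^{-hs}$ maps $\overline\cD$ one to one onto
an annular sector in $|w|<1$, $|\arg w|\le1$. The sector is disjoint from the
disc $|w|\le e^{-h\sigma_3}$, and their union has connected complement. By
Runge's theorem there is a polynomial $\sum_{j\ge j_0}b_jw^{j-j_0}$ that is
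within $\epsilon$ of $g(s)w^{-j_0}$ on the sector and within $\epsilon$ of $0$
on the disc. Cauchy's inequalities bound its coefficients. \qed

\head{Proof of Theorem 3.}

{\sl Step 1. Parameters.} Fix $0<\eta_1<1-\sigma_2$, and then $\delta>0$ with
\[
400\delta\le\eta_1,\qquad10\delta\le2\sigma_1-1,\qquad
\sigma_3:=1-\eta_1-3\delta>\sigma_2. \tag{2.8}
\]
Put $\eta_g=\eta_1+(g-1)\delta$, and let $G$ be the least index with
$\eta_G\ge1-\sigma_1$. Then $2\eta_g\le1-8\delta$ for $g\le G$. We take $j_0$
large in terms of all the data so far, including $\varepsilon$ and $\rho$.

The function $\Phi-F_{M_{j_0}}$ is again a finite sum of terms $X(y)g(s)$ with
$g$ entire. Apply Lemma 6 to each component of each term. We obtain $j_1>j_0$
and continuous functions $b_{ij}:\Omega\to\C^m$, vanishing for $j\ge j_1$,
such that $|b_{ij}(X)|\le M_j^{\sigma_3}$ and
\[
\Big\|\Phi(\cdot,X)-F_{M_{j_0}}(\cdot,X)
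-\Big(\sum_{j\ge j_0}b_{ij}(X)M_j^{-s}\Big)_i\Big\|<\frac\varepsilon4
\qquad(X\in\Omega). \tag{2.9}
\]

Next we choose $j_1<j_2<\dots<j_G$ in turn. By (2.3), each $v_x$ takes
$O(\log M_j)$ values on $B_{ij}$. So for $g\ge2$ we can take $j_g$ so large
that, whenever $j\ge j_g$, the vector
\[
(v_x(y))_{x\text{ a candidate},\ x<M_{j_{g-1}}} \tag{2.10}
\]
takes at most $M_j^{\delta/3}$ values as $y$ runs over $B_{ij}$.

For $1\le g\le G$ and $j_{g-1}\le j<j_g$ put
\[
\kappa_j=\lceil M_j^{1-\eta_g-\delta}\rceil .
\]
For $j\ge j_0$, let $g(j)$ be the largest $g\ge1$ with $j_g\le j$, and let
$g(j)=1$ if there is none. Put
\[
E_j=M_j^{1-\eta_{g(j)}-3\delta}.
\]
These definitions give
\[
|b_{ij}(X)|\le E_j\le\kappa_jM_j^{-\delta}\quad(j_0\le j<j_G),\qquad
E_j\le M_j^{\sigma_1-3\delta}\quad(j\ge j_G). \tag{2.11}
\]

\vskip2mm
{\sl Step 2. A random set of controls.} Say that candidates $x$ and $y$
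{\sl conflict} if $p_x\mid\Nm\tilde y$ or $p_y\mid\Nm\tilde x$. Every
candidate conflicts with itself. A candidate $y<M_{j+1}$ conflicts with
$O(M_j/y)$ candidates $x\in B_{ij}$. Indeed, $p_y\mid\Nm\tilde x$ confines $x$
to at most $d$ residue classes modulo $p_y>2y$. Also $\Nm\tilde y$ has $O(1)$
prime factors exceeding $M_j$, and (2.2) applies to each of them.

We build a finite set $S$ of candidates, treating $j=j_0,\dots,j_G-1$ in
order. For each $i$, let $B$ be the set of candidates in $B_{ij}$ that
conflict with no element chosen at an earlier value of $j$. Apply Lemma 5 to
$B$. From each pool draw four {\sl teams} of $\kappa_j$ elements. The elements
are drawn one at a time, uniformly among those members of the pool that
conflict with nothing chosen so far.

This procedure always succeeds. There are $n_j=4Rm(J+1)\kappa_j$ draws at
stage $j$. The earlier stages exclude
\[
\ll M_j\sum_{j'\ge j_0}\frac{n_{j'}}{M_{j'}}\ll M_jM_{j_0}^{-\eta_1}
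\]
elements of $B_{ij}$. So $|B|\ge|B_{ij}|/4$ by Lemma 3. The draws of stage $j$
itself exclude $O(n_j)$ elements, which is less than half of any pool.

Given the past, a draw at stage $j$ produces any prescribed element with
probability at most $M_j^{-1+o(1)}$. For $j\ge j_{g-1}$ we have
$n_jM_j^{-1+o(1)}\le M_{j+1}^{-\eta_g}$. Summing over the ways of assigning
elements to draws, we obtain
\[
{\rm Prob}(A\subset S)\le\prod_{x\in A}x^{-\eta_g}
\quad\text{for every set $A$ of candidates $\ge M_{j_{g-1}}$.} \tag{2.12}
\]

Distinct elements of $S$ do not conflict. So the primes $p_x$, $x\in S$, are
distinct, and (2.3) gives
\[
v_x(x')=\begin{cases}1&x=x',\\0&x\ne x'\end{cases}\quad(x,x'\in S),\qquad
\sum_{x\in S}|v_x(y)|\log p_x\le\log\Nm\tilde y\quad(y\in\cX). \tag{2.13}
\]

Let $H\subset\cG$ be the group generated by $S$. Let $Y$ be Haar distributed
on the group of characters of $\cG$ that are trivial on $H$. For
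$\theta\in\R^S$ put
\[
Y_\theta(y)=Y(y)\exp\Big(\ii\sum_{x\in S}\theta_xv_x(y)\Big).
\]
Then $Y_\theta(x)=e^{\ii\theta_x}$ for $x\in S$, and $Y_\theta=Y$ on
$\Q_{>0}$. We call $\theta$ {\sl admissible} if it is constant on each team.

\vskip2mm
{\sl Step 3. The disturbance is small.} Call $Y$ {\sl good} if
\[
\Big|\sum_{y\in B_{ij}\setminus S}Y_\theta(y)\ve(y)u_y^\nu\Big|\le E_j
\tag{2.14}
\]
for all $i$, all $j\ge j_0$, all $0\le\nu\le J$ and all admissible $\theta$.
We show that $S$ and its teams can be chosen so that $Y$ is good with
probability at least $1-\rho/4$.

Fix $i,j,\nu$, and put $g=g(j)$. Put two elements of $B_{ij}\setminus S$ in
the same class if they give the same value of $\sum_{x\in\Gamma}v_x(y)$ for
every team $\Gamma$ and, when $g\ge2$, the same vector (2.10). For admissible
$\theta$, the quotient $Y_\theta(y)/Y(y)$ is constant on each class.

Let $M(\Gamma)$ be the left endpoint of the block containing $\Gamma$. By
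(2.13), the number of possible vectors of team sums is
\[
\ll M^{d\epsilon}\prod_\Gamma\ \sum_{k\in\Z}M(\Gamma)^{-\epsilon|k|/d!}
\ll_\epsilon M^{d\epsilon},
\]
because stage $j'$ has only $O(j')$ teams. Taking $\epsilon=\delta/(3d)$, we
see that there are $O(M^{2\delta/3})$ classes.

The mean of $Y(y)\overline{Y(y')}$ is $1$ if $y/y'\in H$, and $0$ otherwise.
Suppose that $y\ne y'$ lie in one class and that
$y/y'=\prod_{x\in S}x^{a_x}$. Then $a_x=v_x(y)-v_x(y')$ by (2.13). So
$(y,y',a)$ is a relation by (2.3), and its support lies in
$S\cap[M_{j_{g-1}},\infty)$.

Let $Z$ be the supremum of the left side of (2.14) over admissible $\theta$.
Apply Cauchy's inequality to the sum over classes, and average first over $Y$
and then over $S$. By (2.12), Lemma 4 and (2.8),
\[
\mathbb E\,Z^2\ll M^{2\delta/3}
\big(M+M^{2-2\eta_g-\eta_1/50+\delta/3}\big)
\ll M^{2-2\eta_g-7\delta}=E_j^2M^{-\delta}.
\]
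By Markov's inequality, the probability that (2.14) fails for some $i,j,\nu$
and some admissible $\theta$ is $\ll\sum_{j\ge j_0}jM_j^{-\delta}$. This is
less than $\rho/4$ for large $j_0$. Hence some outcome of Step 2 has the
required property. We fix it from now on.

\vskip2mm
{\sl Step 4. Cancelling the disturbance.} Let $Y$ be good. To each pool attach
a variable $w'+\ii w''$ in the square $|w'|,|w''|\le1$. Give its four teams
the angles
\[
\pm\arccos w',\qquad\tfrac\pi2\pm\arccos w''.
\]
The four corresponding values of $e^{\ii\theta_x}$ have sum $2(w'+\ii w'')$.
Let $w$ be the vector of all these variables, $w_{ij}$ its part belonging to
$B_{ij}$, and $\theta(w)$ the resulting admissible vector. It depends
continuously on $w$.

For $j_0\le j<j_G$, let $\Lambda_{ij}$ be the map of Lemma 5(c) for the pools
in $B_{ij}$, and write
\[
\Big(\sum_{y\in B_{ij}}Y_{\theta(w)}(y)\ve(y)u_y^\nu\Big)_{0\le\nu\le J}
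=2\kappa_j\Lambda_{ij}w_{ij}+\Delta_{ij}(w). \tag{2.15}
\]
The function $\Delta_{ij}$ is continuous. By Lemma 5(b) and (2.14), its
entries are
\[
\ll\kappa_j(J+1)^21000^{-J}+E_j.
\]
Consider the continuous map $\Psi$ with components
\[
\Psi_{ij}(w)=\frac1{2\kappa_j}\Lambda_{ij}^{-1}
\Big(\big(b_{ij}(Y_{\theta(w)}),0,\dots,0\big)-\Delta_{ij}(w)\Big).
\]
By Lemma 5(c) and (2.11), the entries of $\Psi_{ij}(w)$ are
\[
\ll350^J\big((J+1)^21000^{-J}+M^{-\delta}\big),
\]
and so have modulus less than $1$ when $j_0$ is large. Thus $\Psi$ maps a
finite product of closed squares into itself. By Brouwer's theorem it has a
fixed point $w$. Put $\theta^*=\theta(w)$ and $X=Y_{\theta^*}$. Then the left
side of (2.15) equals $(b_{ij}(X),0,\dots,0)$ for all $i$ and all
$j_0\le j<j_G$.

For $y\in B_{ij}$ and $s\in\cD$, our choices of $h$ and $J$ give
\[
y^{-s}=M^{-s}e^{-hsu_y}
=M^{-s}\sum_{\nu=0}^J\frac{(-hs)^\nu}{\nu!}u_y^\nu+O(M^{-\sigma_1-1}).
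\]
Therefore
\[
\sum_{y\in B_{ij}}X(y)\ve(y)y^{-s}=
\begin{cases}
b_{ij}(X)M_j^{-s}+O(M_j^{-\sigma_1}),&j_0\le j<j_G,\\
O(M_j^{-3\delta}+M_j^{-\sigma_1}),&j\ge j_G.
\end{cases}
\]
In the second line we used (2.14), (2.11) and the fact that these blocks do
not meet $S$. The sum of the error terms over $j\ge j_0$ tends to $0$ as
$j_0\to\infty$. With (2.9) we conclude that
\[
\|F_z(\cdot,Y_{\theta^*})-\Phi(\cdot,Y_{\theta^*})\|<\frac\varepsilon2
\qquad(z=M_j,\ j\ge j_G). \tag{2.16}
\]

\vskip2mm
{\sl Step 5. Positive probability.} Now let $\theta$ be uniform on the torus
$(\R/2\pi d!\,\Z)^S$ and independent of $Y$. The mean of $Y_\theta(y)$
vanishes unless $y\in H$ and $v_x(y)=0$ for all $x\in S$. By (2.13) these two
conditions force $y=1$. Hence $Y_\theta$ has law $\mathbb P$. Since
$Y_\theta=Y$ on $\Q_{>0}$, the event $Y\in\cA$ has probability
$\mathbb P(\cA)\ge\rho$.

Group the terms $y$ of $F_z$ according to the vector
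$v=(v_x(y))_{x\in S}\in(\frac1{d!}\Z)^S$:
\[
F_z(\cdot,Y_\theta)=\sum_ve^{\ii\langle\theta,v\rangle}F_{z,v}(\cdot,Y).
\]
By (2.13), the variables $Y(y)$ within one group are orthonormal, and the
elements of the group satisfy $y\gg2^{|v|_1/d}$. Thus
\[
\mathbb E\|F_{z,v}\|\ll2^{-|v|_1(\sigma_1-1/2)/d},
\]
and $\mathbb E\sum_v|v|_1\|F_{z,v}\|$ is bounded independently of $z$. Hence
there is a constant $C_1$, independent of $z$, such that with probability at
least $1-\rho/4$ the map
\[
\theta\longmapsto F_z(\cdot,Y_\theta)-\Phi(\cdot,Y_\theta)\in L^2(\cD)
\]
is $C_1$-Lipschitz for the maximum norm in $\theta$.

Let $z$ be as in (2.16). With probability at least $\rho/2$, the character $Y$
is good, lies in $\cA$, and satisfies this Lipschitz bound. For such $Y$ we
have $Y_\theta\in\cA$ and
$\|F_z(\cdot,Y_\theta)-\Phi(\cdot,Y_\theta)\|<\varepsilon$ for all $\theta$
within distance $\varepsilon/(2C_1)$ of $\theta^*$. These $\theta$ form a set
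of measure $c_1>0$, independent of $Y$, $z$ and $\cA$. Fubini's theorem gives
the result with $c=c_1\rho/2$. \qed

\section{Proof of Theorems 1 and 2.}

Two more lemmas are needed to return from Theorem 3 to the zeta functions. The
first is standard.

\head{Lemma 7.} For $\xi>0$, $\lambda\in\R$ and $z\ge2$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\Big\|L(\lambda,\xi,s+\ii\tau)
-\sum_{n+\xi<z}\frac{e(\lambda n)}{(n+\xi)^{s+\ii\tau}}\Big\|^2d\tau
\ll z^{1-2\sigma_1}.
\]
The same bound holds for a Dirichlet $L$-function and its partial sum over
$n<z$.

\head{Proof.} Let $T$ be large, $T\le\tau\le2T$ and $s\in\cD$. For a suitable
$C=C(\lambda)$, the function $L(\lambda,\xi,s+\ii\tau)$ equals its partial sum
over $n+\xi<CT$ up to $O(T^{-\sigma_1})$; see [10, Chapter 3]. By the mean
value theorem of Montgomery and Vaughan [15], the integral over $[T,2T]$ is
\[
\ll T^{1-2\sigma_1}+\sum_{z\le n+\xi<CT}\frac{T+n}{(n+\xi)^{2\sigma_1}}
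\ll Tz^{1-2\sigma_1}+T^{2-2\sigma_1}.
\]
Sum over dyadic ranges. For a character $\chi$ modulo $q$, use
$L(s,\chi)=q^{-s}\sum_{a=1}^q\chi(a)\zeta(s,a/q)$. \qed

\head{Lemma 8.} Let $L_1,\dots,L_r$ be as in Theorem 1. There are positive
irrational $\xi_i$ and real $\lambda'_l$ satisfying (2.1), positive integers
$q,q_1,\dots,q_r$, and a complex matrix $A$ with $r$ rows, such that
\[
L_j(s)=\Big(\frac q{q_j}\Big)^{-s}\sum_{i,l}A_{j,(i,l)}
L(\lambda'_l,\xi_i,s)+P_j(s). \tag{3.1}
\]
Here $P_j(s)$ is a finite linear combination of functions $y^{-s}$, with $y$
in the group $\cG$ attached to the $\xi_i$. If (iii) holds, then $A$ has
rank $r$.

\head{Proof.} Call $\alpha$ and $\alpha'$ equivalent if
$\alpha'\in\Q_{>0}\alpha+\Q$. Consider one equivalence class among the
$\alpha_j$. Clearing denominators, we find positive integers $q_j$ such that
the numbers $q_j\alpha_j$ in this class have a common fractional part $\xi$.
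Write $q_j\alpha_j=n_j+\xi$. Then
\[
L_j(s)=q_j^s\sum_{k\ge n_j}\frac{a_j(k)}{(k+\xi)^s},\qquad
a_j(k)=\frac1{q_j}\sum_{c=0}^{q_j-1}
e\Big(\frac{(\lambda_j+c)(k-n_j)}{q_j}\Big).
\]
Extending the sum to all $k\ge0$ changes only finitely many terms. These
account for $P_j$.

Now consider all the frequencies $(\lambda_j+c)/q_j$, from all classes. Choose
$q$ such that $q$ times any rational difference of two frequencies is an
integer. Let the $\lambda'_l$ be the distinct values modulo $1$ of $q$ times
the frequencies. Their pairwise differences are irrational. Let the $\xi_i$ be
the numbers $(c+\xi)/q$, where $0\le c<q$ and $\xi$ runs over the classes.
Splitting $k$ into residue classes modulo $q$ gives (3.1).

Suppose that $(k+\xi)/(k'+\xi')$ is rational, with integers $k,k'\ge0$. Then
$\xi$ and $\xi'$ come from the same class, so $\xi=\xi'$. Since $\xi$ is
irrational, $k=k'$. This proves (2.1).

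Finally, a linear relation among the rows of $A$, with coefficients $c_j$,
gives $\sum c_jq_j^{-s}L_j(s)=\sum c_jq_j^{-s}P_j(s)$. This is an identity of
the form (1.3). \qed

\head{Proof of Theorems 1 and 2.} Taking $E_j=\{\frac34\}$ shows that (i)
implies (ii). If (1.3) holds with $c_k\ne0$, then
$|L_k|\ll1+\sum_{j\ne k}|L_j|$ on the line $\sigma=\frac34$. So (ii) implies
(iii). It remains to prove Theorem 2. The case in which no Dirichlet
$L$-function is added is the implication from (iii) to (i).

Let $(E_j,f_j)$ be the targets for the $L_j$, and let $(E'_k,f'_k)$ be the
zero-free targets for the $L(s,\chi_k)$. By Mergelyan's theorem we may assume
that the $f_j$ are polynomials. Choose $\cD$ to contain all the sets $E_j$ and
$E'_k$. On these sets a holomorphic function on $\cD$ is bounded by a constant
times its norm $\|\cdot\|$.

We apply Section 2 to the $\xi_i$ and $\lambda'_l$ of Lemma 8. Put
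$X_\tau(y)=y^{-\ii\tau}$. For $y\ne1$, the mean of $X_\tau(y)$ over
$0\le\tau\le T$ tends to $0$. So the curve $\tau\mapsto X_\tau$ is
equidistributed in $\Omega$.

By Theorem A, the set of $\tau$ for which
$|L(s+\ii\tau,\chi_k)-f'_k(s)|<\varepsilon/4$ on every $E'_k$ has lower
density at least $2\rho$, for some $\rho>0$. Put
\[
D_z(X)=\max_k\max_{s\in E'_k}
\Big|\sum_{n<z}\chi_k(n)X(n)n^{-s}-f'_k(s)\Big|.
\]
By Lemma 7, for all large $z$ the inequality $D_z(X_\tau)\le\varepsilon/2$
holds on a set of lower density at least $\rho$. The set
$\{D_z\le\varepsilon/2\}$ is closed, so its Haar measure is at least $\rho$.
Hence the open set $\cA_z=\{D_z<3\varepsilon/4\}$ has
$\mathbb P(\cA_z)\ge\rho$. It depends only on $X|_{\Q_{>0}}$. If there are no
characters $\chi_k$, take $\cA_z=\Omega$ and $\rho=1$.

Let $P_j(s,X)$ be obtained from $P_j(s)$ by replacing each $y^{-s}$ by
$X(y)y^{-s}$. Let $A'$ be a right inverse of $A$, and define
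\[
\Phi(s,X)=A'\Big(X(q_j/q)\,(q/q_j)^s
\big(f_j(s)-P_j(s,X)\big)\Big)_{1\le j\le r}.
\]
This has the form required in Theorem 3. Write
$F(s)=(L(\lambda'_l,\xi_i,s))_{i,l}$. By (3.1) there is a constant $C_2>0$
such that
\[
\max_j\max_{s\in E_j}|L_j(s+\ii\tau)-f_j(s)|
\le C_2\|F(\cdot+\ii\tau)-\Phi(\cdot,X_\tau)\|. \tag{3.2}
\]

By Theorem 3 there is $c>0$ such that, for arbitrarily large $z$, the open set
\[
\Big\{X\in\cA_z:\
\|F_z(\cdot,X)-\Phi(\cdot,X)\|<\frac{\varepsilon}{2C_2}\Big\}
\]
has measure at least $c$. So $X_\tau$ lies in this set for a set of $\tau$ of
lower density at least $c$.

Since $c$ does not depend on $z$, Lemma 7 allows us to take $z$ so large that
the following holds outside a set of $\tau$ of upper density at most $c/2$. We
have $\|F(\cdot+\ii\tau)-F_z(\cdot,X_\tau)\|<\varepsilon/(2C_2)$, and each
$L(s+\ii\tau,\chi_k)$ is within $\varepsilon/4$ of its partial sum on $E'_k$.
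By (3.2), all the required inequalities then hold on a set of lower density at
least $c/2$. \qed

\head{Proof of Corollary 1.} We compare coefficients in (1.3), using the
uniqueness theorem for general Dirichlet series.

(a) If $\alpha_1-\alpha_2\in\Z$, the two functions differ by finitely many
terms, so (iii) fails. Conversely, suppose that (1.3) holds. Then
$c_1c_2\ne0$, and the progressions $q_1(n+\alpha_1)$ and $q_2(n+\alpha_2)$
agree apart from finitely many terms. This gives $q_1=q_2$ and
$\alpha_1-\alpha_2\in\Z$.

(b) By hypothesis, the progressions $q_j(n+\alpha_j)$ and $q_k(n+\alpha_k)$
are disjoint unless $q_j=q_k$ and $\alpha_j-\alpha_k\in\Z$. Within one group
of indices related in this way, (1.3) gives
$\sum_jc_je(\lambda_j(n-n_j))=0$ for all large $n$, with fixed integers $n_j$.
The $\lambda_j$ in a group are distinct modulo $1$. So all the $c_j$ vanish,
by Vandermonde's determinant. \qed

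\head{Proof of Corollary 2.} Take as targets polynomials with prescribed
derivatives at the points $s_\nu$, on a closed rectangle containing these
points in its interior. Theorem 1 and Cauchy's inequalities give the first
assertion.

A nontrivial linear combination of the $L_j$ is itself universal. Approximate
$s-s_0$ by its shifts on a small closed disc in $\sigma_1<\sigma<\sigma_2$
with centre $s_0$. By Rouch\'e's theorem, the disc translated by $\ii\tau$
contains a zero for a set of $\tau$ of positive lower density. Each zero
accounts for an interval of $\tau$ of bounded length. This gives the second
assertion. \qed

\section*{References}

\begin{list}{}{\leftmargin=9mm\labelwidth=7mm\itemsep=1pt}

\item[{[1]}] B. Bagchi, The statistical behaviour and universality properties
of the Riemann zeta-function and other allied Dirichlet series, Ph.D. thesis,
Indian Statistical Institute, Calcutta, 1981.

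\item[{[2]}] B. Bagchi, A joint universality theorem for Dirichlet
$L$-functions, Math. Z. {\bf181}(1982), 319--334.

\item[{[3]}] J. W. S. Cassels, Footnote to a note of Davenport and Heilbronn,
J. London Math. Soc. {\bf36}(1961), 177--184.

\item[{[4]}] Y.-M. Chiang and S.-J. Feng, Difference independence of the
Riemann zeta function, Acta Arith. {\bf125}(2006), 317--329.

\item[{[5]}] A. Dubickas, On the linear independence of the set of Dirichlet
exponents, Kodai Math. J. {\bf35}(2012), 642--651.

\item[{[6]}] S. M. Gonek, Analytic properties of zeta and $L$-functions, Ph.D.
thesis, University of Michigan, 1979.

\item[{[7]}] W. Heap, A. Sahay and T. D. Wooley, A paucity problem associated
with a shifted integer analogue of the divisor function, arXiv:2108.00287.

\item[{[8]}] A. Laurin\v cikas, The joint universality of Hurwitz
zeta-functions, \v Siauliai Math. Semin. {\bf3}(11)(2008), 169--187.

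\item[{[9]}] A. Laurin\v cikas, On the Mishou theorem with an algebraic
parameter, Sibirsk. Mat. Zh. {\bf60}(2019), 1379--1388.

\item[{[10]}] A. Laurin\v cikas and R. Garunk\v stis, The Lerch Zeta-function,
Kluwer, Dordrecht, 2002.

\item[{[11]}] Y. Lee, T. Nakamura and \L. Pa\'nkowski, Joint universality for
Lerch zeta-functions, J. Math. Soc. Japan {\bf69}(2017), 153--161.

\item[{[12]}] M. Mine, New developments toward the Gonek Conjecture on the
Hurwitz zeta-function, arXiv:2305.01262.

\item[{[13]}] H. Mishou, The joint value-distribution of the Riemann zeta
function and Hurwitz zeta functions, Lithuanian Math. J. {\bf47}(2007),
32--47.

\item[{[14]}] H. Mishou, The joint universality theorem for a pair of Hurwitz
zeta functions, J. Number Theory {\bf131}(2011), 2352--2367.

\item[{[15]}] H. L. Montgomery and R. C. Vaughan, Hilbert's inequality,
J. London Math. Soc. (2) {\bf8}(1974), 73--82.

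\item[{[16]}] T. Nakamura, The existence and the non-existence of joint
$t$-universality for Lerch zeta functions, J. Number Theory {\bf125}(2007),
424--441.

\item[{[17]}] M. Righetti, A note on the universality of Hurwitz--Lerch zeta
functions, arXiv:1612.00726.

\item[{[18]}] A. Sourmelidis and J. Steuding, On the value-distribution of
Hurwitz zeta-functions with algebraic parameter, arXiv:1807.04124.

\item[{[19]}] E. Szemer\'edi, On sets of integers containing no $k$ elements
in arithmetic progression, Acta Arith. {\bf27}(1975), 199--245.

\item[{[20]}] S. M. Voronin, On the functional independence of Dirichlet
$L$-functions (Russian), Acta Arith. {\bf27}(1975), 493--503.

\end{list}

\end{document}
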